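\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\Spf}{\operatorname{Spf}}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}
\title{Good reduction of Picard--Fuchs equations and Frobenius structures}
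\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}
This article shows that good reduction of a Picard--Fuchs
\emph{equation} at an odd prime forces the existence of a Frobenius
structure, however badly the underlying family of varieties degenerates
there.

\subsection{}
A factor of a Gauss--Manin connection over a number field has nilpotent
$p$-curvature for almost all $p$ (Katz \cite{Kz}). For almost all $p$ it
is even solvable in the generic disc and has a Frobenius structure
\cite[V]{A1}, \cite[22]{Ke}. The proofs discard the primes of bad
reduction of the family. These cannot be read off from the equation: a
factor of rank two may sit in a cohomology group of arbitrarily large
rank, and the family is often unknown. Even for explicit families these
primes call for a separate study, see \cite{BM}.

At a discarded prime, the $p$-adic monodromy theorem \cite{A2}, \cite{Bg}
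and its relative version for curves \cite{DMY} supply a Frobenius only
after a covering, which is in general wildly ramified. One would like to
recognize on the equation that no covering is needed. Over the Robba ring,
a criterion for the existence of a Frobenius structure is the subject of
the conjecture of Dwork discussed by Andr\'e in \cite[7.2]{A2}. Global
criteria are known for \emph{rigid} connections, by Crew \cite{Cr},
Vargas-Montoya \cite{VM} and Esnault--Groechenig \cite{EG}. We give one
for all connections coming from geometry.

Let $L$ be a finite extension of $\Q_p$ with uniformizer $\varpi$. Let $X$
be smooth and projective over $\sO_L$, with geometrically connected
fibres, and let $U$ be the complement of a relative strict normal
crossings divisor $D$. Let $M$ be an integrable algebraic connection on
$U_K$, where $K/L$ is \emph{any} finite extension. We call $M$
\emph{geometric} if each irreducible constituent of $M_{\bar K}$ is, at
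the generic point, a subquotient of $H^*_{dR}(V/\bar K(X))$ for some
smooth projective variety $V$ over $\bar K(X)$. Let $R(M)\in\,]0,1]$ be
the radius of convergence of $M$ at the generic point of the special
fibre.

\begin{thm}\label{gap}
If $M$ is geometric, then $R(M)\le|\varpi|$ or $R(M)=1$. In the second
case the semisimplification of $M$ has a Frobenius structure.
\end{thm}

There is no hypothesis on $p$, on the rank, on the ramification of $K$, or
on $V$. For $L$ unramified the constant $|p|$ is optimal for every $p$
(\ref{LT}). Since an equation with integral coefficients has radius at
least $|p|^{1/(p-1)}$, one obtains:

\begin{cor}\label{good}
Let $y'=A(z)y$ be a geometric system over $\bar\Q_p(z)$, with $p$ odd.
Suppose that $A$ has Gauss norm $\le1$, and that the non-apparent
singularities are defined over an unramified extension of $\Q_p$ and are
distinct modulo $p$. Then the system is solvable in the generic disc, its
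$p$-curvature is nilpotent, and its semisimplification has a Frobenius
structure.
\end{cor}

\subsection{}
A connection of radius $>|\varpi|$ need not be a crystal, but it can be
pulled back by any morphism defined modulo $\varpi$, in particular by
Frobenius. The main point is a transfer theorem (\ref{transfer}): if $M$
maps non-trivially to the cohomology of a semistable family over a
covering $Y$ of $X$, then $F^*M$ maps non-trivially to the cohomology of
\emph{the same family}. Frobenius therefore permutes a finite set
containing $M$.

This last step is the one used for rigid connections in \cite{Cr},
\cite{EG}; the transfer theorem takes the place of rigidity. To prove it
we join $Y$ to its Frobenius twist by a family of curves over a disc.
Such deformations are familiar in the theory of the Hyodo--Kato
isomorphism, see \cite{CI}. The covering $Y\to X$ does not deform along
with $Y$. It does so modulo $\varpi$, and this is enough to carry $M$
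along isomonodromically.

\subsection{}
Because Theorem \ref{gap} is uniform in $K$, it has consequences over
$\bar\Q$. It bounds the global inverse radius of a Picard--Fuchs equation
linearly in its height (\ref{size}). This leads to a Northcott property in
which \emph{the degree of the field of definition is not bounded}.

\begin{thm}\label{north}
Fix a non-zero $Q\in\bar\Q[z]$, integers $n,d$ and a real number $H$.
Consider the geometric systems $Q\,y'=P\,y$, where $P\in M_n(\bar\Q[z])$
has degree $\le d$ and its vector of coefficients has Weil height $\le H$.
Their semisimplifications fall into finitely many isomorphism classes.
\end{thm}

The same holds in any algebraic family of connections on any curve
(\ref{family}). In rank one, on a projective curve, it says that the
torsion points of the universal vector extension of the Jacobian have
height tending to infinity, a phenomenon studied by P.~Cohen \cite{Co}.

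\subsection{}
Sections \ref{s1} and \ref{s2} treat connections of large radius, and
\S\ref{s3} collects what is needed on semistable families. The transfer
theorem is proved in \S\ref{s4}, Theorem \ref{gap} in \S\ref{s5}, and
Theorem \ref{north} in \S\ref{s6}. We do not know whether
$R(M)=|\varpi|$ can occur, nor whether \ref{good} holds for $p=2$.

\section{Connections of large radius}\label{s1}

\subsection{}
We keep the notation $L,X,D,U,K$, with $|p|=1/p$. Let $k$ be the residue
field of $L$ and $q$ its cardinality. The letter $F$ denotes the $q$-power
Frobenius of any log scheme of characteristic $p$. We give $X$ the log
structure defined by $D$.

A \emph{log connection} is a vector bundle $N$ on $X_K$ with an integrable
connection having logarithmic poles along $D_K$. By GAGA it may be viewed
as algebraic or analytic. The regular connections on $U_K$ are the
restrictions of log connections. Geometric connections are regular
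\cite{Kz}.

A \emph{chart} is a non-empty affine open $\Spf A$ of the $p$-adic
completion of $X$, with \'etale coordinates $x_1,\dots,x_r$ whose product
defines $D$. Some of the $x_i$ may be units. Put
$\theta_i=x_i\,\partial/\partial x_i$. The Taylor series of a section $s$
of $N$ over the chart is
\[ \tau(s)=\sum_{\alpha\in\N^r}\binom{\theta}{\alpha}(s)\,\xi^\alpha . \]
Let $R(N)$ be the supremum of the $\rho\le1$ such that all these series
converge for $|\xi_i|\le\rho$. The spectral norm of $A\otimes K$ is the
Gauss norm, so $R(N)$ is the usual generic radius. It depends only on the
generic fibre of $N$, and it is the minimum of the radii of the
constituents \cite[6.2]{Ke}.

\begin{defn}
A log connection, or a regular connection, has \emph{large radius} if its
radius is $>|\varpi|$.
\end{defn}

\subsection{Pull-back by a morphism defined modulo $\varpi$}\label{pull}
Let $N$ have large radius. Let $T$ be a fine log formal scheme, flat and
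topologically of finite type over $\sO_K$. If two log $\sO_L$-morphisms
$a,b:T\to X$ agree modulo $\varpi$, then locally
$b^*x_i=a^*x_i\,(1+\xi_i)$ in the log structure, with
$\xi_i\in\varpi\sO_T$. Thus
\begin{equation}\label{taylor}
b^*s\longmapsto\sum_\alpha a^*\Bigl(\binom{\theta}{\alpha}s\Bigr)\xi^\alpha
\end{equation}
converges. By the usual formal identities it defines a horizontal
isomorphism $b^*N\cong a^*N$ on $T_K$, which satisfies the cocycle
condition and commutes with horizontal maps.

Since $X$ is log smooth, any log $k$-morphism $w:T/\varpi\to X_k$ lifts
locally. Gluing by \eqref{taylor} gives a vector bundle $w^*N$ on $T_K$,
with an integrable log connection relative to $K$. Its formation commutes
with pull-back in $T$.

We shall use the \emph{chain rule}. If $T$ is log smooth, the Taylor
series of $a^*N$ is obtained from that of $N$ by substituting for the
$\xi_i$ power series with integral coefficients and no constant term. It
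therefore converges on the same polydisc. For $b_1,b_2:T'\to T$ congruent
modulo $\varpi$, the isomorphism $b_2^*a^*N\cong b_1^*a^*N$ is the same
whether it is computed on $T$ or on $X$.

\subsection{Frobenius}
Taking for $w$ the composite $X_{\sO_K}/\varpi\to X_k\xrightarrow{F}X_k$
defines a $K$-linear functor $N\mapsto F^*N$; compare \cite{Bt} and
\cite[\S3]{EG}. One has $F^*(N(-jD))=(F^*N)(-qjD)$, and a morphism over
$U_K$ extends to $X_K$ after such a twist. So $F^*$ is also defined on
regular connections of large radius on $U_K$.

A \emph{Frobenius structure} on $M$ is an isomorphism $F^{m*}M\cong M$ for
some $m\ge1$. For $X=\bP^1$ one may use the lift $z\mapsto z^{q^m}$ away
from the singular discs, and one gets a strong Frobenius structure in
Dwork's sense.

The next lemma is a global form of the theorem of Christol--Dwork on
Frobenius antecedents \cite{CD}.

\begin{lemma}\label{frob}
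Let $N$ have large radius.

a) One has $R(F^*N)\ge R(N)$, with strict inequality if $R(N)<1$. Moreover
$w^*F^*N=(F\circ w)^*N$ for every $w$ as in \ref{pull}.

b) The functor $F^*$ is fully faithful, both on log connections and on
regular connections of large radius. It preserves absolute irreducibility
over $U_K$.
\end{lemma}

\begin{proof}
On a chart, let $\varphi$ be the lift of $F$ with $\varphi^*x_i=x_i^q$.
The Taylor series of $\varphi^*s$ is obtained from that of $s$ by
substituting $\eta_i=(1+\xi_i)^q-1$ for $\xi_i$. If $|\xi_i|\le\rho<1$,
then
\[ |\eta_i|\le\lambda(\rho):=\max_{1\le j\le q}
\Bigl|\binom qj\Bigr|\rho^j<\rho . \]
Since $\lambda$ is continuous, this gives the inequalities in a). The last
formula of a) is the chain rule.

For b) we may enlarge $K$, and assume $\mu_q\subset K$. Then $\varphi$ is
the quotient map for the action $x_i\mapsto\zeta_ix_i$ of
$\Gamma=\mu_q^r$. If $\rho_0=\max_{\zeta\in\mu_q}|\zeta-1|$, then
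\[ \lambda(\rho_0)=|p|^{p/(p-1)}<|\varpi| . \]
Hence the operator $\sum_\alpha(\zeta-1)^\alpha\binom\theta\alpha$
converges on $\varphi^*N$ for every $\zeta\in\Gamma$. It is
$\zeta$-semilinear, and it fixes the sections $\varphi^*s$ because $\eta$
vanishes at $\xi=\zeta-1$. So it is the natural action of $\zeta$.

It follows that a horizontal map $\varphi^*N\to\varphi^*N'$ commutes with
$\Gamma$, and so comes from a unique horizontal map $N\to N'$. Likewise a
saturated horizontal subsheaf $P\subset\varphi^*N$ is closed, hence stable
under $\Gamma$. It equals $\varphi^*(P^\Gamma)$: this holds off $D$ by
Galois descent, and both sheaves are saturated since $\varphi$ is flat.

The isomorphisms \eqref{taylor} respect horizontal maps and horizontal
subsheaves. By uniqueness, the descended objects therefore agree on the
overlaps of charts, and they glue. Twisting by multiples of $D$ gives full
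faithfulness over $U_K$.
\end{proof}

\section{Examples}\label{s2}

\subsection{Kummer equations}
As $a$ runs through $\bar\Q_p$, the radii of $zy'=ay$ are dense in
$]0,1]$. The equation is geometric if and only if $a\in\Q$. Its radius is
then $1$ if $|a|\le1$, and at most $|p|^{p/(p-1)}$ otherwise. So the gap
in \ref{gap} is peculiar to geometric connections.

\subsection{Colliding singularities}
The equation $(1+pz)y'=y$ has the algebraic solution $(1+pz)^{1/p}$, and
radius $|p|^{1/(p-1)}$. Its singularities $-1/p$ and $\infty$ meet modulo
$p$. The hypothesis of good reduction of $(X,D)$ thus cannot be dropped.

\subsection{Optimality}\label{LT}
Let $h\ge3$. By Honda--Tate theory, some abelian variety over a finite
field $k$ has $p$-divisible group $G_0\times G_0^\vee$, with $G_0$ of
dimension $1$ and height $h$, and has a polarization inducing the evident
duality. Lift $G_0$ to a formal group $G$ over $W(k)$. By the theorem of
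Serre--Tate we get an abelian scheme $X$ over $W(k)$ with $p$-divisible
group $G\times G^\vee$.

Let $M$ be the factor of rank one of $[p]_*\sO$ attached to a non-trivial
character of $G[p](\bar K)$. It is geometric and invariant under
translation, so its radius can be computed at the origin. There it is the
radius of the largest open disc in $G$ over which the corresponding cyclic
covering splits.

The Newton polygon of $[p]_G$ has vertices $(1,1)$ and $(p^h,0)$. So the
preimage of the open disc of radius $|p|^{p^h/(p^h-1)}$ consists of $p^h$
discs, while the preimage of any larger disc is connected. Therefore
\[ R(M)=|p|^{p^h/(p^h-1)}, \]
which tends to $|p|$ as $h\to\infty$.

\section{Semistable families and log crystalline cohomology}\label{s3}

In this section and the next, $X$ has relative dimension one.

\subsection{Alterations}
By a \emph{log curve} over $\sO_K$ we mean a projective semistable curve
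$\sY$, with smooth geometrically connected generic fibre $Y$, together
with disjoint marked sections in its smooth locus. It carries the log
structure defined by these sections and the special fibre. It is log
smooth and saturated over $\sO_K$ with its standard log structure.

\begin{prop}\label{alter}
Let $M$ be an absolutely irreducible geometric connection on $U_K$. After
a finite extension of $K$, there exist a log curve $\sY$, a dominant log
morphism $g:\sY\to X$, a proper, log smooth and saturated morphism
$f:\sZ\to\sY$, and a non-zero horizontal map
\[ M\otimes K(Y)\longrightarrow H^i_{dR}(Z^\circ/K(Y)) \]
for some $i$. Here $Z^\circ$ is the open part of the generic fibre of $f$
where the log structure is trivial.
\end{prop}

\begin{proof}
Gauss--Manin connections of smooth projective families are semisimple
\cite[4.2.6]{De}. So there is a smooth projective $V$, over a finite
extension $E$ of $\bar K(X)$, with a non-zero horizontal map
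$M\otimes E\to H^i_{dR}(V)$. Choose $(E,V,i)$ with $\dim V$ minimal. We
may assume $V$ geometrically connected.

The map remains non-zero in $H^i_{dR}(V^\circ)$ for every dense open
$V^\circ$, even after a finite extension of $E$. Indeed, the kernel of
restriction is a sum of Gysin images from smooth projective varieties of
smaller dimension \cite[8.2.8]{De}. If the image of $M\otimes E$ lay in
it, semisimplicity would contradict minimality.

Descend $E$ and $V$ to a finite extension of $K$, and choose a projective
model of $V$ over the normalization of $X$ in the descended field. By
de Jong's theorem \cite[5.9]{dJ2}, after altering base and model we get a
tower of pointed projective semistable curves
\[ \sZ_s\to\dots\to\sZ_1\to\sZ_0 \]
and a proper closed subset $B_0\subset\sZ_0$ with the following property.
Each $\sZ_j\to\sZ_{j-1}$ is smooth outside $B_{j-1}$, where $B_j$ is the
union of the marked sections and the preimage of $B_{j-1}$. (If
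$\dim V=0$, take $s=0$.)

By semistable reduction for curves \cite[5.8]{dJ1}, after enlarging $K$
there is a log curve $\sY$ dominating $\sZ_0$ whose boundary contains the
preimages of $B_0$ and $D$. Pull the tower back to $\sY$, and let $\sZ$ be
its top. Near a node, each stage has an equation $xy=a$ with $a$
invertible off the boundary. So each stage is log smooth and saturated for
the boundary log structures.

Finally, $Z^\circ\to V_{K(Y)}$ is finite \'etale over some dense open
$V^\circ$. Pull-back by a finite \'etale covering is injective on
cohomology, whence the last assertion.
\end{proof}

\subsection{Reminders}\label{crys}
Put $\sY_1=\sY/p$. Consider pairs $(T,z)$, where $T$ is as in \ref{pull}
and $z:T/p\to\sY_1$ is a log morphism, \emph{not assumed to be
$\sO_K$-linear}. Let $\sK(T,z)$ be the log crystalline cohomology of
$z^*(\sZ/p)$ relative to $T$, with $p$ inverted. Let $\sE^j(T,z)$ be its
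cohomology sheaves on $T_K$. We use four standard facts.

\medskip
1) The complex $\sK(T,z)$ is perfect, and its formation commutes with
derived pull-back in $T$ (\cite[6.10]{Ka}, \cite[1.11]{Be}).

\medskip
2) Relative Frobenius induces an isomorphism
$\sK(T,F\circ z)\cong\sK(T,z)$, compatible with 1). This is
\cite[2.24]{HK}; it applies because saturated morphisms are of Cartier
type modulo $p$ \cite{Ts}.

\medskip
3) If $T$ is log smooth over $\sO_K$, the $\sE^j(T,z)$ carry integrable
log connections relative to $K$, compatible with 1) and 2). They come from
base change to the divided power envelope of the log diagonal, which is
flat over $T$. Two morphisms $T'\to T$ which agree modulo $p$ factor
through this envelope. So the identification of the two pull-backs given
by 1) is the Taylor series of the connection.

\medskip
4) The sheaf $\sE:=\sE^i(\sY,\mathrm{id})$ is the relative log de Rham
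cohomology of $\sZ_K/Y$ with its Gauss--Manin connection \cite[6.4]{Ka}.
It is locally free \cite[\S7]{IKN}, with generic fibre
$H^i_{dR}(Z^\circ/K(Y))$.

\section{A transfer theorem}\label{s4}

\subsection{Statement}
Let $\sY$, $g$, $\sE$ be as in \S\ref{s3}. We assume that $K/L$ is totally
ramified.

\begin{thm}\label{transfer}
Let $N$ be a log connection of large radius. If there is a non-zero
horizontal map $g^*N\to\sE$ at the generic point of $Y$, then there is
also a non-zero horizontal map $g^*F^*N\to\sE$ at that point.
\end{thm}

We first isolate an elementary remark.

\begin{lemma}\label{tors}
Let $G$ be a finite module over a noetherian $K\langle v\rangle$-algebra.
Suppose that $G$ has an additive operator $\delta$ with
$\delta(as)=va's+a\delta(s)$ for $a\in K\langle v\rangle$. Then $v-c$ is
injective on $G$ for every non-zero $c\in\sO_K$.
\end{lemma}

\begin{proof}
The $(v-c)$-power torsion $G_0$ is stable under $\delta$, and $v$ is
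invertible on it. It is killed by some $(v-c)^j$. If $j\ge1$, applying
$\delta$ to $(v-c)^js=0$ gives $jv(v-c)^{j-1}s=0$ for all $s\in G_0$. By
descending induction, $G_0=0$.
\end{proof}

\subsection{Proof of Theorem \ref{transfer}}
There are four steps. Let $\Delta\subset Y$ be the divisor of marked
points. The given map is horizontal, so it has no poles outside $\Delta$.
It thus defines a horizontal map $g^*N\to\sE(\nu\Delta)$ for some
$\nu\ge0$.

\medskip
1) \emph{A family of curves.} Let $\pi$ be a uniformizer of $K$, and
$W=W(k)$. Give $W[[u]]$ the log structure defined by $u$. The surjection
$W[[u]]\to\sO_K$, $u\mapsto\pi$, defines an exact closed immersion. It
identifies
\[ \sO_K/p=k[u]/(u^{e}),\qquad \sO_K/\varpi=k[u]/(u^{e'}), \]
where $e$ and $e'$ are the ramification indices of $K$ over $\Q_p$ and
over $L$.

The obstructions to lifting $\sY$ log smoothly along the infinitesimal
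neighbourhoods of this immersion lie in coherent $H^2$ groups
\cite[3.14]{Ka}. These vanish on a curve over an affine base. So $\sY$
lifts, with its marked sections, to a proper log smooth formal curve over
$W[[u]]$.

Let $\fB=\Spf\sO_K\langle v\rangle$, with the log structure defined by
$\pi$ and $v$. Pull the lifted curve back to $\fB$ by the $W$-linear map
\[ u\longmapsto\pi v . \]
We get a proper log smooth curve $\fY\to\fB$, and $\fY$ is log smooth over
$\sO_K$. Since $p$ divides $(\pi v)^e$, there is a projection
\[ z:\fY/p\longrightarrow\sY_1 . \]
Since $\varpi$ divides $(\pi v)^{e'}$, it induces
$\fY/\varpi\to\sY/\varpi$. Composing with $g$ gives a log $k$-morphism
\[ w:\fY/\varpi\longrightarrow X_k . \]

\medskip
2) \emph{Two fibres.} For $c\in\sO_K$ non-zero, let $(\sY_c,z_c,w_c)$ be
the fibre at $v=c$, and let $Y_c$ be its generic fibre. For $c=1$ we
recover $\sY$, the identity, and the reduction of $g$.

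For $c=\pi^{q-1}$ we write $(\sY',z',w')$. The endomorphism $u\mapsto u^q$
of $k[u]/(u^e)$ is the Frobenius $F$, log structure included. So $\sY'/p$
is the Frobenius twist of $\sY_1$. The relative Frobenius
$\bar\Phi:\sY_1\to\sY'/p$ is $\sO_K$-linear and satisfies
\begin{equation}\label{rel}
z'\circ\bar\Phi=F,\qquad w'\circ\bar\Phi\equiv F\circ g\pmod\varpi .
\end{equation}

\medskip
3) \emph{Isomonodromy.} On $\fY_K$ put $\sN=w^*N$. This is where large
radius is needed. Still writing $\Delta$ for the marked divisor, put
\[ \sG=\sN^\vee\otimes\sE^i(\fY,z)(\nu\Delta). \]
This coherent sheaf has an integrable log connection \emph{relative to
$K$}, and not merely relative to the disc.

Locally on $\fY$ the derivation $v\,d/dv$ lifts to a log derivation. By
\ref{tors}, $v-c$ is therefore injective on $\sG$ and on all the
$\sE^j(\fY,z)$, for $c\neq0$. By \ref{crys}.1), the fibre of $\sG$ at $c$
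is then
\[ \sG_c=(w_c^*N)^\vee\otimes\sE^i(\sY_c,z_c)(\nu\Delta). \]

Let $H^j$ be the hypercohomology groups, on $\fY_K$, of the relative log
de Rham complex $\sG\to\sG\otimes\omega^1_{\fY/\fB}$. They are finite
$K\langle v\rangle$-modules, by properness. They carry the Gauss--Manin
action of $v\,d/dv$, so by \ref{tors} again they have no $(v-c)$-torsion.
The long exact sequence for multiplication by $v-c$ gives
\[ H^0/(v-c)H^0=H^0(Y_c,\sG_c)^\nabla . \]
As $K\langle v\rangle$ is a principal ideal domain, the dimension of this
space is the rank of $H^0$. It is thus independent of $c\ne0$.

It is non-zero for $c=1$, by hypothesis. Taking $c=\pi^{q-1}$, we get a
non-zero horizontal map
\[ h':w'^*N\longrightarrow\sE^i(\sY',z')(\nu\Delta). \]

\medskip
4) \emph{Pull-back by Frobenius.} Cover the completion of $\sY$ by affine
opens $\fU$, so that each marked point of the special fibre lies in only
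one of them. By log smoothness, $\bar\Phi$ lifts on $\fU$ to a log
$\sO_K$-morphism $\Phi:\fU\to\sY'$. It is finite and surjective onto the
corresponding open of $\sY'$. So it is faithfully flat on the generic
fibres, which are smooth curves. Also $\Phi^*\Delta=q\Delta$.

By \eqref{rel}, \ref{frob}.a) and \ref{crys}.1), 2), there are horizontal
isomorphisms over $\fU_K$
\[ \Phi^*w'^*N=g^*F^*N,\qquad
\Phi^*\sE^i(\sY',z')=\sE^i(\fU,F)\cong\sE . \]
Hence $\Phi^*h'$ is a horizontal map $g^*F^*N\to\sE(q\nu\Delta)$ over
$\fU_K$.

On an overlap we have two lifts $\Phi_1,\Phi_2$, which agree modulo $p$.
The resulting identification of the two pull-backs of $w'^*N$ is the
Taylor series of $w'^*N$, by the chain rule. That of the two pull-backs of
$\sE^i(\sY',z')$ is the Taylor series of $\sE^i(\sY',z')$, by
\ref{crys}.3). The map $h'$ is horizontal and continuous, so it
intertwines these two series. Therefore the $\Phi^*h'$ glue.

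The glued map is non-zero by faithful flatness, and algebraic by GAGA.
\qed

\section{The gap theorem}\label{s5}

\subsection{}
The following statement contains Theorem \ref{gap}. Here $X$ has any
dimension.

\begin{thm}\label{main}
A geometric connection $M$ of large radius on $U_K$ has radius $1$. If it
is semisimple, then $F^{m*}M\cong M$ for some $m\ge1$.
\end{thm}

\begin{proof}
We may enlarge $K$, since connections which become isomorphic over an
extension are isomorphic. We may also replace $L$ by an unramified
extension, which replaces $F$ by a power. Passing to constituents, we may
assume $M$ absolutely irreducible. It then suffices to show that
$F^{m*}M\cong M$ for some $m\geq1$, for this forces $R(M)=1$ by
\ref{frob}.a).

\medskip
a) Suppose that $X$ is a curve. Choose $\sY$, $g$, $\sE$ by \ref{alter},
and enlarge $L$ so that $K/L$ is totally ramified. Let $\sS$ be the set of
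isomorphism classes of absolutely irreducible regular connections $M'$ of
large radius on $U_K$ which admit a non-zero horizontal map $g^*M'\to\sE$
at the generic point of $Y$. It contains $M$.

The generic fibre of such an $M'$ embeds in the generic fibre of $\sE$,
viewed as a differential module over $K(X)$. This module has finite
length, so $\sS$ is finite. By \ref{transfer} and \ref{frob}, $F^*$ maps
$\sS$ injectively to itself. So it is a permutation of $\sS$, and $M$ is
periodic.

\medskip
b) In general, embed $X$ in a projective space over $\sO_L$. By Bertini's
theorem, after an unramified extension some linear section of $X_k$ is a
smooth curve transverse to the strata of $D_k$. The lifts of this linear
space to $\sO_L$ are Zariski dense in the Grassmannian. We may therefore
lift the curve to a linear section $C\subset X$ whose generic fibre is as
general as we please.

Then $M|_C$ is geometric. By the Lefschetz theorem,
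$\pi_1((C\cap U)(\C))\to\pi_1(U(\C))$ is surjective, for a chosen
embedding $K\subset\C$. So $M|_C$ is absolutely irreducible. It has large
radius by the chain rule. By a) and \ref{frob}.a), for some $m$,
\[ (F^{m*}M)|_C=F^{m*}(M|_C)\cong M|_C . \]
The regular connections $F^{m*}M$ and $M$ thus have isomorphic monodromy
representations. Hence they are isomorphic.
\end{proof}

\begin{cor}\label{integral}
Suppose that the ramification index of $L$ is $<p-1$. Let $M$ be a
geometric connection on $U_K$ which admits a stable lattice at the generic
point of the special fibre. Then $R(M)=1$, the reduction of the lattice
has nilpotent $p$-curvature, and the semisimplification of $M$ has a
Frobenius structure.
\end{cor}

\begin{proof}
The lattice gives $R(M)\ge|p|^{1/(p-1)}>|\varpi|$, so \ref{main} applies.
Nilpotence of the $p$-curvature is equivalent to $R(M)>|p|^{1/(p-1)}$
\cite[III.5]{DGS}.
\end{proof}

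Corollary \ref{good} is the case where $X=\bP^1$, $L$ is unramified, and
$D$ is the set of non-apparent singularities.

\begin{rems}
a) A single prime can thus certify that an equation is \emph{not} a factor
of any Picard--Fuchs equation. It suffices that the conditions of good
reduction in \ref{good} hold there, and that the $p$-curvature is not
nilpotent.

b) The condition on $L$ in \ref{integral} resembles the one in Raynaud's
criterion for good reduction of coverings \cite{Ra}. Here it bears on the
base alone, and $M$ may be defined over an arbitrarily ramified field.
\end{rems}

\section{Heights of Picard--Fuchs equations}\label{s6}

\subsection{Denominators}
Let $S\subset\bP^1(\bar\Q)$ be finite. Call a prime $p$ \emph{exceptional}
if $p=2$, if $p$ ramifies in the field generated by the points of $S$, or
if two points of $S$ meet modulo a place above $p$.

Let $y'=Ay$ be a geometric system of rank $n$ over a number field, whose
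non-apparent singularities lie in $S$. Define $A_m$ by $y^{(m)}=A_my$. For
a finite place $v$, let $R_v$ be the generic radius, and put
$a_v=\max(1,|A|_v)$, using the Gauss norm. Absolute values extend the
usual ones on $\Q$. Sums over places are weighted by the local degree
divided by the global degree.

\begin{prop}\label{size}
If $v$ lies over a non-exceptional prime $p$, then for $m\ge n$
\begin{equation}\label{DR}
\Bigl|\frac{A_m}{m!}\Bigr|_v\le p^{(n-1)\lfloor\log_pm\rfloor}\,a_v^{2m}.
\end{equation}
Moreover
\[ \sum_{v}\log\frac1{R_v}\ \le\ 2\sum_{v}\log a_v
+\sum_{p\ \mathrm{exceptional}}\frac{\log p}{p-1}. \]
\end{prop}

\begin{proof}
At every finite place one has $|A_m|_v\le a_v^m$, hence
\[ |A_m/m!|_v\le(a_v\,p^{1/(p-1)})^m,\qquad R_v^{-1}\le a_v\,p^{1/(p-1)}. \]
Let $p$ be non-exceptional. If $a_v\ge p^{1/2}$, then
$a_v\ge p^{1/(p-1)}$ and \eqref{DR} follows. If $a_v<p^{1/2}$, then
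$R_v>|p|$, so $R_v=1$ by \ref{main}. The theorem of Dwork--Robba
\cite[IV.3]{DGS} then gives
\[ |A_m/m!|_v\le p^{(n-1)\lfloor\log_pm\rfloor}\max_{j<n}|A_j|_v , \]
which again implies \eqref{DR}. In both cases $R_v^{-1}\le a_v^2$. Summing
over $v$ gives the last inequality.
\end{proof}

\subsection{Proof of Theorem \ref{north}}
We use the determinant method, in a $p$-adic form close to that of
\cite{HB}. Let $S$ consist of $\infty$ and the roots of $Q$. We may assume
that $\deg Q\le d$ and that the coefficients of $Q$ are algebraic
integers. Let $t$ be the vector of coefficients of $P$, and
$P_m=Q^mA_m$. Then $P_0=1$ and
\[ P_{m+1}=QP_m'-mQ'P_m+P_mP . \]
So the entries of $P_m$ are polynomials in $(t,z)$, with integral
coefficients, of total degree $\le(d+1)m$.

Let $\Sigma$ be the set of those $t$ of height $\le H$ for which the
system is geometric. Let $T$ be an irreducible component of its Zariski
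closure. Fix an embedding $\bar\Q\subset\C$. Geometric systems are
regular, so their semisimplifications are determined by the traces of
their monodromy. It therefore suffices to show that these traces are
constant on $T(\C)$. Suppose that they are not.

\medskip
1) \emph{Good primes.} Put $V=T\times\bA^1$ and $\delta=\dim V$. Let $E$
be a number field over which $Q$ and $T$ are defined, and let $B$ be the
image of $\sO_E[t,z]$ in $E[V]$. Among the coordinates choose
$y_1,\dots,y_\delta$ algebraically independent on $V$.

Call $p$ \emph{good} if it is not exceptional and if, for every prime
$\mathfrak p$ of $E$ above $p$:
\begin{itemize}
\item $Q$ is non-zero modulo $\mathfrak p$;
\item $B/\mathfrak pB$ is a domain in which the $y_i$ are algebraically
independent;
\item no matrix $P_m$ vanishes in $M_n(B/\mathfrak pB)$.
\end{itemize}
Almost all primes are good. For the last condition this is Proposition
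\ref{app}.

\medskip
2) \emph{A determinant.} Let $m\ge n$ be large, and put $b=(d+2)m$. Let
$r$ be the dimension of the space of functions on $V$ induced by
polynomials of degree $\le b$, and let $r'=\binom{m+\delta}{\delta}$. Then
$r=O(m^\delta)$, so $r'\ge\epsilon r$ with $\epsilon>0$ independent of
$m$.

Choose monomials $f_1,\dots,f_r$ forming a basis of that space. The points
$(t,z)$, with $t\in\Sigma\cap T$ and $z$ a root of unity, are Zariski
dense in $V$ and have height $\le H$. So among them there are
$\xi_1,\dots,\xi_r$ with
\[ \Theta=\det\bigl(f_i(\xi_j)\bigr)\neq0 . \]
Write $\|\xi\|_v$ for the maximum of $1$ and the absolute values of the
coordinates. At every place $|\Theta|_v\le\prod_j\|\xi_j\|_v^{b}$, up to a
factor $r!$ if $v$ is archimedean.

\medskip
3) \emph{The estimate at a good prime.} Let $v$ lie over a prime
$\mathfrak p$ of $E$ of good residue characteristic $p$. Let $\Lambda$ be
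the image in $E[V]$ of the polynomials of degree $\le b$ over the local
ring $\sO_{E,\mathfrak p}$. It is free of rank $r$ and contains the $f_i$.

Choose an entry $P_*$ of $P_m$ which is non-zero in $B/\mathfrak pB$. The
products of $P_*$ with the $r'$ monomials of degree $\le m$ in the $y_i$
lie in $\Lambda$. They are linearly independent in $B/\mathfrak pB$, hence
in $\Lambda/\mathfrak p\Lambda$. So they form part of a basis of
$\Lambda$, and $|\Theta|_v$ is at most the absolute value of the
determinant formed with that basis.

At $\xi_j$ we have $a_v\le\|\xi_j\|_v$. Applying \eqref{DR} to the $r'$
rows containing $P_*$, we obtain
\[ |\Theta|_v\le
\bigl(|m!|_v\,p^{(n-1)\lfloor\log_pm\rfloor}\bigr)^{r'}
\prod_j\|\xi_j\|_v^{b+2m}. \]

\medskip
4) \emph{The product formula.} Since almost all primes are good,
\[ \sum_{p\ \mathrm{good}}\log|m!|_p=-m\log m+O(m). \]
By Chebyshev's estimate, $\sum_p\lfloor\log_pm\rfloor\log p=O(m)$. Hence
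\[ 0=\sum_v\log|\Theta|_v\le
\log r!+r(b+2m)H-r'\bigl(m\log m-O(m)\bigr). \]
Dividing by $rm$ gives $\epsilon\log m\le O(1)$, which is false for large
$m$. \qed

\begin{cor}\label{family}
Let $C$ be a smooth curve over $\bar\Q$. Let $(M_t)$ be an algebraic
family of connections on $C$, parametrized by a locally closed subvariety
$T$ of a projective space. The geometric $M_t$, for $t\in T(\bar\Q)$ of
bounded height, have finitely many semisimplifications up to isomorphism.
\end{cor}

\begin{proof}
After shrinking $C$, choose a finite \'etale map $\gamma$ from $C$ onto an
open subset of $\bA^1$. Stratify $T$ so that the bundles $\gamma_*M_t$
admit a basis depending algebraically on $t$ over each stratum. Each
stratum then maps to a space of systems as in \ref{north}, and bounded
height is preserved. If $M_t$ is geometric, so is $\gamma_*M_t$. Finally
$M_t$ is a direct summand of $\gamma^*\gamma_*M_t$.
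\end{proof}

\appendix
\section{On $p$-curvatures in a family}

\subsection{}
We use the notation of the proof of Theorem \ref{north}. Thus $T$ is an
irreducible variety of systems $Qy'=Py$ with $Q$ fixed. Put
$U=\bP^1\setminus S$.

\begin{prop}\label{app}
Suppose that the traces of monodromy are not all constant on $T(\C)$.
Then, for almost all $\mathfrak p$, no $P_m$ vanishes identically on the
reduction of $T\times\bA^1$ modulo $\mathfrak p$.
\end{prop}

\begin{proof}
Join two algebraic points with different traces by an irreducible curve,
and normalize it. We may thus replace $T$ by a smooth affine curve over
$\bar\Q$. Let $\bar T$ be its smooth completion.

Choose a cyclic vector $e$ for the generic member of the family, over
$\bar\Q(T)(z)$. Writing $\nabla$ for the action of $d/dz$, we have
\[ \nabla^ne+b_1\nabla^{n-1}e+\dots+b_ne=0 . \]
Each point of $\bar T\setminus T$ defines a valuation $\omega$ of
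$\bar\Q(T)$. We extend it to $\bar\Q(T)(z)$ as a Gauss valuation.

Suppose that $\omega(b_j)\ge0$ for all such $\omega$ and all $j$. Then the
$\nabla^je$ span a stable lattice at each $\omega$. Together with the
given family on $U\times T$, these lattices define a reflexive sheaf on
the smooth surface $U\times\bar T$. It is locally free and stable under
$\nabla$. The traces of monodromy then extend holomorphically to the
compact curve $\bar T(\C)$, and are constant. This is excluded.

So $a=\max_j(-\omega(b_j)/j)$ is positive for some $\omega$. After a
ramified covering of $\bar T$ we may assume that $a$ is an integer. Let
$s$ be a local parameter at $\omega$. The operator $s^a\nabla$ preserves
the lattice with basis $(s^a\nabla)^je$, $0\le j<n$. Modulo $s$ it acts
linearly, through a companion matrix which is not nilpotent.

All this persists modulo almost every prime. There $\nabla$ is therefore
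not nilpotent, nor is the $p$-curvature $\nabla^p$. But if $P_m$ vanished
modulo $\mathfrak p$, so would $P_{pm}$, and the $p$-curvature would be
nilpotent.
\end{proof}

\end{document}
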